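\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\ovt}{\mathbin{\overline\otimes}}

\begin{document}

\title[Local observables in integrable field theories]{Local observables in integrable field theories\\ and the $O(N)$ sigma model}
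\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that integrable quantum field theories in two dimensions have local observables in all sufficiently large double cones. The result holds for every factorizing S-matrix without bound states whose derivative is $O(\cosh\theta)$. It requires neither a diagonal S-matrix nor a sign condition at zero rapidity. This solves the inverse scattering problem for the $O(N)$ sigma models, with the same proviso of a minimal length as in the known scalar case. It also covers bosonic scattering functions and $T\overline T$ deformations. The proof uses a comparison of left and right multiplication resembling the one behind the resonance phenomenon of Houdayer and Marrakchi. In higher dimensions this comparison becomes an exact resonance relation, and it shows that the Grosse--Lechner models have no local observables at all.
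\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

An integrable quantum field theory on two-dimensional Minkowski space is specified by its masses and its two-particle S-matrix $S(\theta)$. The \emph{inverse scattering problem} asks for a local theory that realizes these data. A basic example is the $O(N)$ nonlinear sigma model, whose S-matrix was found by Zamolodchikov and Zamolodchikov \cite{ZZ79}.

Schroer proposed to construct first the observables localized in wedges \cite{Sc97}. This was carried out by Lechner for scalar $S$ \cite{Le03} and by Lechner--Sch\"utzenhofer in general \cite{LS14}. One obtains a von Neumann algebra $\cM$, attached to the right wedge $W_R=\{x\in\R^2\mid x^1>|x^0|\}$, with a cyclic and separating vacuum vector $\Omega$. Write $\cM_x$ for its translate by $x$. For $y-x\in W_R$, the double cone $O=(W_R+x)\cap(-W_R+y)$ has \emph{width} $\sqrt{-(y-x)^2}$, and its algebra of observables is the relative commutant
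\[
\cA(O)=\cM_x\cap\cM_y'.
\]
The difficulty is to show that such a relative commutant is not $\C1$.

Buchholz and Lechner reduced this question to the \emph{modular nuclearity condition} \cite{BL04}. It holds for the constant functions $S=\pm1$ \cite{BL04,Le05}. Lechner established it for regular scalar $S$ with $S(0)=-1$ \cite{Le08}. In its corrected form, due to Alazzawi--Lechner \cite{AL17}, that argument applies to double cones above a minimal width, and it extends to diagonal S-matrices of the same fermionic type. Tanimoto obtained further diagonal examples by another method \cite{Ta14}.

For non-diagonal $S$, the method of \cite{AL17} needs an analytic intertwiner with the antisymmetric Fock space. Its existence for the $O(N)$ models was left as a conjecture. To our knowledge, the existence of local observables has remained open for these models, for nonconstant scalar $S$ with $S(0)=1$, and in the presence of the factor $e^{\ri\kappa\sinh\theta}$. This last factor arises from warped convolutions \cite{GL07,BLS11} and from $T\overline T$ deformations \cite{SZ17}.

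Our main theorem treats all these cases together. S-matrices are defined in Section~\ref{sec:wedges}. We call $S$ \emph{tame} if it is continuously differentiable on $\R$ and there is $\tau\geq0$ such that
\begin{equation}\label{tame}
\|S'(\theta)\|\leq\tau\cosh\theta\qquad(\theta\in\R).
\end{equation}
Let $N$ be the number of particle species and $m$ the smallest mass, and put
\begin{equation}\label{s0}
s_0=\frac{250+3\log\bigl(N(1+\tau)\bigr)}{m}.
\end{equation}

\begin{letterthm}\label{main local}
Let $S$ be a tame S-matrix and let $O$ be a double cone of width greater than $s_0$. Then $\cA(O)$ is a factor of type $\III_1$, and $\Omega$ is cyclic and separating for $\cA(O)$.
\end{letterthm}

Cyclicity of $\Omega$ for some double cone is the input needed for the scattering theory of \cite{Le08,LS14,AL17}. By those results, the model is then asymptotically complete, and its scattering operator is the factorizing one determined by $S$.

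\begin{lettercor}\label{main examples}
The conclusion of Theorem~\ref{main local} holds in the following cases.
\begin{enumerate}[\rm (i)]
\item $S$ is the S-matrix of the $O(N)$ sigma model, with $N\geq3$.
\item More generally, $S$ is \emph{regular}, that is, bounded and analytic on a strip $-\varepsilon<\operatorname{Im}\zeta<\pi+\varepsilon$. There is no restriction on $S(0)$.
\item $S(\theta)=e^{\ri\kappa\sinh\theta}S_1(\theta)$, where $\kappa>0$ and $S_1$ is regular.
\end{enumerate}
\end{lettercor}

\subsection{Modular nuclearity}
Let $\Delta$ be the modular operator of $(\cM,\Omega)$ and let $U_s$ be the translation by $(0,s)$. Theorem~\ref{main local} is a consequence of the following estimate.

\begin{letterthm}\label{main nuclear}
Let $S$ be a tame S-matrix. For every $s\geq s_0$, the map
\[
\Xi_s:\cM\longrightarrow\cH,\qquad X\longmapsto\Delta^{1/4}U_sX\Omega
\]
is nuclear.
\end{letterthm}

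\subsection{Left and right multiplication and the resonance property}
The strategy resembles a step in the solution of Connes' bicentralizer problem by Houdayer and Marrakchi \cite{HM26}. They also have to control a commutant whose elements cannot be exhibited. They map a tensor product into one Hilbert space in two ways, by left and by right multiplication, and show that the two maps differ by a bicharacter. Comparing them confines a joint spectrum to a \emph{resonance set}, and for flows this leads to discreteness \cite[Section~7]{HM26}. We borrow this mechanism for Theorem~\ref{main higher} below, but none of their theorems.

In our setting, left and right multiplication add a particle at the first and at the last position of a wave function. They differ by a product of S-matrices. For $S(\theta)=e^{\ri\kappa\sinh\theta}$, every $n$-particle wave function satisfies
\[
\Psi(\theta_1,\dots,\theta_n)
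=\exp\Bigl(\ri\kappa\sum_{j}\sinh(\theta_j-\theta_1)\Bigr)\Psi(\theta_2,\dots,\theta_n,\theta_1),
\]
and the phase is a bicharacter in the momentum of one particle and the total momentum.

Put $D_j=-\ri\,\partial/\partial\theta_j$. For a vector in the range of $\Xi_s$, left multiplication controls the positive part of $D_1$, and right multiplication controls the negative part of $D_n$. Neither bound gives any compactness by itself. The comparison of the two sides transports each bound to the other end, and confines every $D_j$ to a window whose size we can estimate. It remains to count the states in this window. A diamagnetic inequality reduces the count to that of a free Bose gas, so that no intertwiner is needed.

In higher dimensions, the edge of the wedge has translations. Moving to infinity along the edge makes the comparison exact, as averaging does in \cite{HM26}, and the resulting resonance relation gives the opposite answer.

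\begin{letterthm}\label{main higher}
In spacetime dimension $d\geq3$, consider the Grosse--Lechner deformation of the free massive scalar field with parameter $\kappa\neq0$. Every bounded operator that commutes with the fields of a right wedge and with the fields of a left wedge is a scalar. In particular, all double cone algebras are trivial.
\end{letterthm}

Buchholz--Lechner--Summers had shown that the vacuum is not cyclic for these algebras \cite{BLS11}. For $d=2$, the same deformation is the model with $S(\theta)=e^{\ri\kappa\sinh\theta}$, up to the normalization of $\kappa$ \cite{GL07}. By Corollary~\ref{main examples}, it does have local observables.

\subsection{Perspectives}
We do not remove the minimal width, and the constants in \eqref{s0} are far from optimal. For the $O(N)$ models one expects observables in arbitrarily small double cones, and this remains open. Bound states are excluded by the definition of an S-matrix used here.

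\section{Wedge algebras associated with an S-matrix}\label{sec:wedges}

We recall the construction of the wedge algebra and state the one result about it that we use. Inner products are linear in the first variable.

\subsection{S-matrices}
Let $\cK=\C^N$, with an involution $\alpha\mapsto\overline\alpha$ of the index set and masses $m_\alpha=m_{\overline\alpha}>0$. Put $M=\operatorname{diag}(m_\alpha)$ and $m=\min_\alpha m_\alpha$.

\begin{definition}[\cite{LS14}]
An \emph{S-matrix} is a bounded continuous function $S$ from the strip $0\leq\operatorname{Im}\zeta\leq\pi$ to $\mathbb B(\cK\otimes\cK)$, analytic in the interior, such that for all $\theta,\theta'\in\R$ the following hold.
\begin{enumerate}[\rm (i)]
\item $S(\theta)^*=S(\theta)^{-1}=S(-\theta)$.
\item $S(\theta)_{12}S(\theta+\theta')_{23}S(\theta')_{12}=S(\theta')_{23}S(\theta+\theta')_{12}S(\theta)_{23}$.
\item $S(\theta)(M\otimes1)=(1\otimes M)S(\theta)$.
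\item $S^{\alpha\beta}_{\gamma\delta}(\theta)=S^{\overline\delta\,\overline\gamma}_{\overline\beta\,\overline\alpha}(\theta)$ and $S^{\alpha\beta}_{\gamma\delta}(\ri\pi-\theta)=S^{\overline\gamma\,\alpha}_{\delta\,\overline\beta}(\theta)$.
\end{enumerate}
\end{definition}

\begin{example}\label{examples}
A regular S-matrix has a bounded derivative on $\R$ by Cauchy's estimate, so it is tame. If $S$ is a tame S-matrix and $\kappa\geq0$, then so is $e^{\ri\kappa\sinh\theta}S(\theta)$.

The $O(N)$ S-matrix \cite{ZZ79,LS14} is a combination of three constant $O(N)$-invariant operators. With $a=1/(N-2)$, the coefficients are
\[
\sigma(\zeta)=Q(\zeta)Q(\ri\pi-\zeta),\qquad
-\frac{2\pi\ri a}{\zeta}\,\sigma(\zeta),\qquad
-\frac{2\pi\ri a}{\ri\pi-\zeta}\,\sigma(\zeta),
\]
where
\[
Q(\zeta)=\frac{\Gamma(a+z)\Gamma(\frac12+z)}{\Gamma(\frac12+a+z)\Gamma(z)},
\qquad z=-\frac{\ri\zeta}{2\pi}.
\]
The function $Q$ is analytic for $\operatorname{Im}\zeta>-\min(\pi,2\pi a)$ and vanishes at $0$. By Stirling's formula, it is bounded on closed horizontal strips in that region. Hence this S-matrix is regular.
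\end{example}

Thus Corollary~\ref{main examples} follows from Theorem~\ref{main local}.

\subsection{The Fock space and the wedge algebra}
On $\rm L^2(\R^n,\cK^{\otimes n})$, the operators
\[
(\rho_j\Psi)(\theta)=S(\theta_{j+1}-\theta_j)_{j,j+1}\,
\Psi(\theta_1,\dots,\theta_{j+1},\theta_j,\dots,\theta_n)
\qquad(1\leq j<n)
\]
generate a unitary representation of the symmetric group. Let $P_n$ be the projection onto its space $\cH_n$ of invariant vectors, and put $\cH=\C\Omega\oplus\bigoplus_{n\geq1}\cH_n$. For $\Psi\in\cH_n$, the function $|\Psi(\theta)|^2$ is symmetric.

The operators $D_j=-\ri\,\partial/\partial\theta_j$ act on $\mathrm L^2(\R^n,\cK^{\otimes n})$, and $e^{\ri tD_j}$ replaces $\theta_j$ by $\theta_j+t$. They need not preserve $\cH_n$. We write $D$ for $D_1$ when $n=1$. Let $M_j$ be the mass operator on the $j$-th tensor factor. On $\cH_n$, the translations, the energy and the boosts are given by
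\[
U(x)=\prod_je^{\ri M_j(x^0\cosh\theta_j-x^1\sinh\theta_j)},\qquad
H=\sum_jM_j\cosh\theta_j,\qquad
\Delta^{\ri t}=e^{2\pi\ri t\sum_jD_j}.
\]
Define an antiunitary involution by
\[
(J\Psi)^{\alpha_1\cdots\alpha_n}(\theta_1,\dots,\theta_n)
=\overline{\Psi^{\overline\alpha_n\cdots\overline\alpha_1}(\theta_n,\dots,\theta_1)}.
\]
This formula makes sense on all of $\mathrm L^2(\R^n,\cK^{\otimes n})$, where $JD_1J=-D_n$.

For $h\in\cH_1$, left multiplication and its adjoint are
\[
z^\dagger(h)\Psi=\sqrt{n+1}\,P_{n+1}(h\otimes\Psi),\qquad
z(h)\Psi=\sqrt n\,\iota_h\Psi\qquad(\Psi\in\cH_n).
\]
Here $\iota_h$ takes the inner product with $h$ in the first variable. For $h\in\cH_1$ in the domain of $\Delta^{-1/2}$, put
\[
\phi(h)=z^\dagger(h)+z(J\Delta^{-1/2}h).
\]
If $h=J\Delta^{-1/2}h$, this operator is essentially self-adjoint on the vectors of finite particle number. Let $\cM$ be the commutant of all the corresponding unitaries $e^{\ri\phi(h)}$.

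\begin{theorem}[\cite{BL04,LS14,AL17}]\label{wedge}
The vector $\Omega$ is cyclic and separating for $\cM$, with modular operator $\Delta$ and modular conjugation $J$. Moreover, $\cM_x=U(x)\cM U(x)^*$ is contained in $\cM$ for every $x\in\overline{W_R}$.
\end{theorem}

The multiples of $\Omega$ are the only vectors fixed by $\Delta^{\ri t}$, so the vacuum state has trivial centralizer. Hence $\cM$ is a factor of type $\III_1$ \cite{Lo79}.

By the Paley--Wiener theorem, the domain of $e^{\pi D/2}$ is the Hardy space of the strip $-\pi/2<\operatorname{Im}\zeta<0$. If $F$ is bounded and continuous on the closed strip and analytic inside, multiplication by $F$ preserves this domain and
\begin{equation}\label{shift}
e^{\pi D/2}Fk=F(\,\cdot-\ri\pi/2)\,e^{\pi D/2}k.
\end{equation}
The same rule for the simultaneous shift of all variables gives
\begin{equation}\label{damping}
\Xi_s(X)=e^{-sH}\Delta^{1/4}X\Omega\qquad(X\in\cM,\ s\geq0).
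\end{equation}
We also recall that $\|\Delta^{1/4}X\Omega\|\leq\|X\|$.

\section{One-sided estimates}\label{sec:one-sided}

We show that the range of $\Xi_s$ satisfies an exponential bound on the positive part of $D_1$ and on the negative part of $D_n$. The constants do not depend on $n$. The first lemma is the initial step of the analyticity argument of \cite{Le08}. We do not iterate it.

From now on, $s$ is fixed and $\sigma=sm\geq1$. We write $x_\pm=\max(\pm x,0)$.

\begin{lemma}\label{contraction}
Let $X\in\cM$ with $\|X\|\leq1$ and put $\Phi=X\Omega$. For all $n\geq1$ and $k\in\cH_1$,
\[
\|\iota_k\Phi_n\|\leq\sqrt5\,\|e^{-\pi D_+}k\|.
\]
\end{lemma}

\begin{proof}
Suppose first that $k$ is in the domain of $\Delta^{-1/2}=e^{-\pi D}$, and put $h=J\Delta^{-1/2}k$. Then $\phi(h)=z^\dagger(h)+z(k)$. This is a linear combination of two fields whose closures commute with $X$, and $\phi(h)\Omega=h$. Testing the commutation relation against $\cH_{n-1}$ gives
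\[
\sqrt n\,\iota_k\Phi_n=(Xh)_{n-1}-z^\dagger(h)\Phi_{n-2},
\]
where $\Phi_{-1}=0$. The right side has norm at most $(1+\sqrt{n-1})\|h\|$. Hence $\|\iota_k\Phi_n\|\leq2\|e^{-\pi D}k\|$.

For general $k$, write $k=k'+k''$ with $k'=1_{[0,\infty)}(D)k$. Then
\[
\|\iota_k\Phi_n\|\leq2\|e^{-\pi D}k'\|+\|k''\|\leq\sqrt5\,\|e^{-\pi D_+}k\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{first variable}
With the same notation, $\|e^{\pi D_1/2}U_s\Phi_n\|^2\leq N$.
\end{lemma}

\begin{proof}
Put $v(\theta)=e^{-\ri sM\sinh\theta}$ and $w(\theta)=e^{-sM\cosh\theta}$. On $\cH_n$ we have $U_s=v^{\otimes n}$. The factors acting on the other variables are unitary and commute with $D_1$. It is therefore enough to estimate $\Phi'=(v\otimes1)\Phi_n$.

The function $w$ is bounded on the strip $-\pi/2\leq\operatorname{Im}\zeta\leq0$, and $w(\theta-\ri\pi/2)=v(\theta)^*$. For $k$ in the domain of $e^{\pi D/2}$, formula \eqref{shift} gives $v^*e^{\pi D/2}k=e^{\pi D/2}wk$. Lemma~\ref{contraction} then yields
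\[
\|\iota_{e^{\pi D/2}k}\Phi'\|=\|\iota_{e^{\pi D/2}wk}\Phi_n\|
\leq\sqrt5\,\|e^{-\pi|D|/2}wk\|.
\]
Square this inequality and sum over an orthonormal basis of the range of $1_{[-a,a]}(D)$. Letting $a\to\infty$, we obtain
\[
\|e^{\pi D_1/2}\Phi'\|^2\leq5\,\|e^{-\pi|D|/2}w\|_{\HS}^2
=\frac5{\pi^2}\int_\R\Tr\bigl(w(\theta)^2\bigr)\,\rd\theta\leq N.
\]
The last step uses $\sigma\geq1$ and $\int_\R e^{-2\cosh\theta}\,\rd\theta<1$.
\end{proof}

For $n\geq1$, let $\cQ_n$ be the space of all $\Psi\in\cH_n$ for which
\[
q_n(\Psi)=\|e^{\pi D_1/4}\Psi\|^2+\|e^{-\pi D_n/4}\Psi\|^2+\|e^{sH}\Psi\|^2
\]
is finite. It is a Hilbert space for the norm $q_n^{1/2}$.

\begin{proposition}\label{bounded into Q}
For every $X\in\cM$ and $n\geq1$, we have
\[
q_n\bigl(\Xi_s(X)_n\bigr)\leq(1+2\sqrt N)\,\|X\|^2.
\]
\end{proposition}

\begin{proof}
Assume $\|X\|\leq1$. Put $Y=U_sXU_s^*\in\cM$ and $\Psi=\Xi_s(X)=\Delta^{1/4}Y\Omega$. The $D_j$ commute, so the Cauchy--Schwarz inequality for their joint spectral measure gives
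\[
\|e^{\pi D_1/4}\Psi_n\|^2
\leq\|e^{\pi D_1/2}(Y\Omega)_n\|\,\|\Delta^{1/2}Y\Omega\|\leq\sqrt N.
\]
Here we used Lemma~\ref{first variable} and $\|\Delta^{1/2}Y\Omega\|=\|Y^*\Omega\|\leq1$.

The conjugation $J$ exchanges left and right multiplication. Since $J\Psi=\Xi_s(X^*)$ and $JD_1J=-D_n$, the same estimate for $X^*$ gives $\|e^{-\pi D_n/4}\Psi_n\|^2\leq\sqrt N$. Finally, $\|e^{sH}\Psi\|\leq1$ by \eqref{damping}.
\end{proof}

\section{Comparison of left and right multiplication}\label{sec:comparison}

We now combine the two one-sided bounds. The S-matrix relates the spectral measures of the $D_j$, and this confines all of them at once. Tameness is used only here.

Throughout this section, $n\geq1$, $r\in\R$, and $\Psi\in\cQ_n$ satisfies
\begin{equation}\label{level}
\|\Psi\|=1,\qquad q_n(\Psi)\leq e^{2r}.
\end{equation}
We write $\langle A\rangle$ for the expectation of $A$ in $\Psi$, and we put
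\[
E(\theta)=\sum_j\cosh\theta_j,\qquad R=\frac r\sigma.
\]
Let $\mu_j$ be the spectral measure of $D_j$ in $\Psi$, and let $f_j(t)=\langle e^{\ri tD_j}\rangle$ be its Fourier transform.

\begin{lemma}\label{moments}
We have $n\leq\langle E\rangle\leq R$ and $\langle E^2\rangle\leq R^2$. Moreover,
\[
\int x_+\,\rd\mu_1(x)\leq2r,\qquad\int x_-\,\rd\mu_n(x)\leq2r.
\]
\end{lemma}

\begin{proof}
Since $H\geq mE$ pointwise, we have $\langle e^{2\sigma E}\rangle\leq e^{2r}$. The function $(\log y)^2$ is increasing and concave on $[e,\infty)$, and $2\sigma E\geq2$. Jensen's inequality gives $\langle E^2\rangle\leq R^2$. The bounds on $\langle E\rangle$ follow because $E\geq n$. In particular, $r\geq1$. Another application of Jensen's inequality gives
\[
\exp\Bigl(\frac\pi2\int x_+\,\rd\mu_1\Bigr)
\leq1+\|e^{\pi D_1/4}\Psi\|^2\leq e^{3r}.
\]
The proof for $\mu_n$ is the same.
\end{proof}

\begin{lemma}\label{comparison}
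Put $L_0=2+4\tau R^2/n$. Then
\[
|f_i(t)-f_j(t)|\leq L_0|t|\qquad(1\leq i,j\leq n,\ t\in\R).
\]
\end{lemma}

\begin{proof}
We may assume that $n\geq2$ and $|t|\leq1$. Fix $j<n$ and write $u=\theta_{j+1}-\theta_j$. The definition of $\rho_j$ gives
\[
(\rho_je^{\ri tD_{j+1}}\rho_j\Psi)(\theta)
=\bigl(S(u)S(u-t)^{-1}\bigr)_{j,j+1}\,(e^{\ri tD_j}\Psi)(\theta).
\]
Since $\rho_j$ is self-adjoint and fixes $\Psi$, we obtain
\[
|f_{j+1}(t)-f_j(t)|
\leq\int_{\R^n}\|S(u)-S(u-t)\|\,|\Psi(\theta)|\,|(e^{\ri tD_j}\Psi)(\theta)|\,\rd\theta.
\]
By \eqref{tame},
\[
\|S(u)-S(u-t)\|\leq\tau|t|\max\bigl(\cosh u,\cosh(u-t)\bigr)
\leq2\tau|t|\sqrt{\cosh u\,\cosh(u-t)}.
\]
Replacing $\theta_j$ by $\theta_j+t$ changes $u$ into $u-t$. The Cauchy--Schwarz inequality therefore gives
\[
|f_{j+1}(t)-f_j(t)|\leq2\tau|t|\,\langle\cosh u\rangle.
\]
Now $\cosh u\leq2\cosh\theta_j\cosh\theta_{j+1}$ and $|\Psi|^2$ is symmetric. Hence
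\[
\langle\cosh u\rangle\leq\frac{2\langle E^2\rangle}{n(n-1)}\leq\frac{2R^2}{n(n-1)}.
\]
Summing over at most $n-1$ consecutive indices proves the lemma.
\end{proof}

\begin{proposition}\label{confinement}
Put $L=10r+8\tau R^2/n$. Then
\[
1-\operatorname{Re}f_j(t)\leq L|t|\qquad(1\leq j\leq n,\ t\in\R).
\]
\end{proposition}

\begin{proof}
For $a>0$, consider the bounded function
\[
\varphi_a(x)=\frac x{1+x^2/a^2}=a^2\int_0^\infty e^{-at}\sin(tx)\,\rd t.
\]
Lemma~\ref{comparison} gives $|\int\varphi_a\,\rd\mu_1-\int\varphi_a\,\rd\mu_n|\leq L_0$. By Lemma~\ref{moments}, $\int\varphi_a\,\rd\mu_n\geq-2r$ and $\int(\varphi_a)_+\,\rd\mu_1\leq2r$. Consequently,
\[
\int|\varphi_a|\,\rd\mu_1
=2\int(\varphi_a)_+\,\rd\mu_1-\int\varphi_a\,\rd\mu_1\leq6r+L_0.
\]
Letting $a\to\infty$ gives $\int|x|\,\rd\mu_1\leq6r+L_0$. Since $1-\cos y\leq|y|$, it follows that $1-\operatorname{Re}f_1(t)\leq(6r+L_0)|t|$. Applying Lemma~\ref{comparison} once more, we get
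\[
1-\operatorname{Re}f_j(t)\leq(6r+2L_0)|t|\leq L|t|,
\]
because $r\geq1$.
\end{proof}

\section{The modular nuclearity theorem}\label{sec:nuclearity}

We count the wave functions that satisfy the estimates of the previous section. The count must gain a factor $1/n!$ from the symmetry of $\cH_n$, although $P_n$ does not commute with the $D_j$. We obtain this factor by dominating integral kernels pointwise, as in Simon's diamagnetic inequality for bosons \cite{Si76}.

\subsection{A diamagnetic inequality}
For $L>0$, put $g(x)=(1+x^2/L^2)^{-1}$ and $G=\prod_{j=1}^ng(D_j)$.

\begin{lemma}\label{diamagnetic}
Let $L\geq n$ and $A>0$, and let $\chi$ be the indicator function of $\{E\leq A\}$. Then
\[
\|G\chi P_n\|_{\HS}^2\leq N^ne^{2A}\Bigl(\frac{2eL}n\Bigr)^n.
\]
\end{lemma}

\begin{proof}
The operator $g(D)$ is convolution by the positive function $\gamma(\theta)=\frac L2e^{-L|\theta|}$. Since $\chi$ is symmetric, the kernel of $G\chi P_n$ has the form
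\[
\frac1{n!}\sum_{\pi}\prod_j\gamma(\theta_j-\theta'_{\pi(j)})\,\chi(\theta')\,u_\pi(\theta').
\]
The sum runs over all permutations, and each $u_\pi(\theta')$ is a product of S-matrices, hence a unitary on $\cK^{\otimes n}$.

Put $c(\theta)=e^{-\cosh\theta}$, so that $\chi(\theta')\leq e^A\prod_jc(\theta'_j)$. Let $P_n^+$ be the ordinary symmetrization on the scalar space $\mathrm L^2(\R^n)$. At every point, the operator norm of the above kernel is at most $e^A$ times the kernel of $(g(D)c)^{\otimes n}P_n^+$. Therefore
\[
\|G\chi P_n\|_{\HS}^2\leq N^ne^{2A}\,\Tr(P_n^+T^{\otimes n}),
\qquad T=c\,g(D)^2c.
\]
We have $0\leq T\leq1$ and $\Tr T=\|\gamma\|_2^2\|c\|_2^2\leq L$. For $0<y\leq1/2$, the generating function of the symmetric powers gives
\[
y^n\Tr(P_n^+T^{\otimes n})\leq\det(1-yT)^{-1}\leq e^{2yL}.
\]
It remains to take $y=n/(2L)$.
\end{proof}

\subsection{The dimension estimate}

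\begin{proposition}\label{dimension}
Suppose that $s\geq s_0$. Let $V\subset\cQ_n$ be a nonzero subspace on which $q_n(\Psi)\leq e^{2r}\|\Psi\|^2$. Then
\[
r\geq\sigma n\qquad\text{and}\qquad\dim V\leq e^{r/2}.
\]
\end{proposition}

\begin{proof}
Every unit vector $\Psi\in V$ satisfies \eqref{level}. Lemma~\ref{moments} gives $R\geq n$, which is the first assertion. Take $L$ as in Proposition~\ref{confinement}, and note that $L\geq n$. The formula
\[
-\log g(x)=2\int_0^\infty(1-\cos tx)\,e^{-Lt}\,\frac{\rd t}t
\]
and that proposition give $\langle-\log g(D_j)\rangle\leq2$. Hence $\langle-\log G\rangle\leq2n$.

Let $\Pi$ be the spectral projection of $G$ for $[e^{-32n},1]$, and let $\chi$ be the indicator function of $\{E\leq16R\}$. Markov's inequality gives
\[
\|(1-\Pi)\Psi\|\leq\tfrac14,\qquad\|(1-\chi)\Psi\|\leq\tfrac14.
\]
Thus $\|\Pi\chi\Psi\|\geq1/2$, and $\|G\chi\Psi\|\geq e^{-32n}/2$. The operators $G$ and $\chi$ do not depend on $\Psi$. Summing over an orthonormal family in $V$ and using Lemma~\ref{diamagnetic}, we obtain
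\[
\dim V\leq4e^{64n}\|G\chi P_n\|_{\HS}^2
\leq4e^{64n}N^ne^{32R}\Bigl(\frac{2eL}n\Bigr)^n.
\]
Put $x=R/n\geq1$. Then $L/n=10\sigma x+8\tau x^2\leq10(\sigma+\tau)x^2$ and $x^{2n}\leq e^{nx}=e^R$. Since $1\leq n\leq R$, it follows that
\[
\log\dim V\leq R\,\bigl(103+\log(N(\sigma+\tau))\bigr).
\]
Finally, $\sigma\geq250+3\log(N(1+\tau))$ by \eqref{s0}. In particular, $\log\sigma\leq\sigma/40$, and
\[
103+\log(N(\sigma+\tau))\leq103+\frac\sigma{40}+\log(N(1+\tau))\leq\frac\sigma2.
\]
As $R\sigma=r$, this proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main nuclear}]
Let $I_n:\cQ_n\to\cH_n$ be the inclusion. Proposition~\ref{dimension} applies to the spectral subspace of $|I_n|$ for $[e^{-r},\infty)$. This subspace is zero if $r<\sigma n$, and it has dimension at most $e^{r/2}$ otherwise. Hence $I_n$ is of trace class, with
\[
\|I_n\|_1\leq\int_{\sigma n}^\infty e^{r/2}e^{-r}\,\rd r=2e^{-\sigma n/2}.
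\]
By Proposition~\ref{bounded into Q}, the $n$-particle component of $\Xi_s$ is the composition of $I_n$ with a map $\cM\to\cQ_n$ of norm at most $(1+2\sqrt N)^{1/2}$. These components are therefore nuclear, and their nuclear norms are summable. The vacuum component has rank one. Thus $\Xi_s$ is nuclear.
\end{proof}

\section{Local observables}\label{sec:local}

The passage from nuclearity to local observables follows \cite{BL04,Le08}. We give the argument in order to make clear that one value of $s$ suffices. We use the theorem of Buchholz--D'Antoni--Longo \cite{BDL90}: if $\mathcal N\subset\cM$ are factors with a common cyclic and separating vector $\Omega$, and if the map $\mathcal N\ni X\mapsto\Delta_{\cM}^{1/4}X\Omega$ is nuclear, then there is a type $\mathrm I$ factor between $\mathcal N$ and $\cM$.

\begin{proof}[Proof of Theorem~\ref{main local}]
Write $\cM_s=U_s\cM U_s^*$, and let $O_s$ be the double cone with $\cA(O_s)=\cM\cap\cM_s'$. Every double cone of width $s$ is the image of $O_s$ under a Poincar\'e transformation. Fix $s\geq s_0$.

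\emph{The algebra $\cA(O_s)$.} By Theorem~\ref{main nuclear} and the result just quoted, we can write
\[
\cH=\cH_a\otimes\cH_b,\qquad
\cM=\mathcal P\ovt\mathbb B(\cH_b),\qquad
\cM_s=1\otimes\mathcal R,
\]
where $\mathcal P$ and $\mathcal R$ are factors of type $\III_1$. Then $\cA(O_s)=\mathcal P\ovt\mathcal R'$ is a factor of type $\III_1$, and $\Omega$ is separating for it. Moreover,
\begin{equation}\label{normal}
\cA(O_s)'=\mathcal P'\ovt\mathcal R,\qquad\cM\cap\cA(O_s)'=\cM_s.
\end{equation}

\emph{The algebra at infinity is trivial.} Suppose that $Y\in\cM_{ks}$ for every integer $k\geq1$. By \eqref{damping}, $\Delta^{1/4}Y\Omega=e^{-ksH}\xi_k$ with $\|\xi_k\|\leq\|Y\|$. Since $H\geq m$ on $\Omega^\perp$, we get $Y\Omega\in\C\Omega$. Hence $Y$ is a scalar.

\emph{Cyclicity.} Let $\mathcal B$ be the von Neumann algebra generated by all translates of $\cA(O_s)$, and let $e\in\mathcal B'$ be the projection onto $\overline{\mathcal B\Omega}$. By \eqref{normal}, $e\in\mathcal P'\ovt\mathcal R$. Let $Y=1\otimes(\omega\otimes\mathrm{id})(e)\in\cM_s$ be a normal slice of $e$.

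For $k\geq1$, the algebra $\cA(O_s+(0,ks))$ is contained in $1\otimes\mathcal R$ and commutes with $e$. It therefore commutes with $Y$. Applying the translates of \eqref{normal} inductively shows that $Y\in\cM_{ks}$ for all $k$. So every such slice is a scalar, and $e\in\mathcal P'\otimes1=\cM'$. Since $e\Omega=\Omega$ and $\Omega$ is separating for $\cM'$, we conclude that $e=1$.

Now let $O$ have width greater than $s_0$. After a Poincar\'e transformation, $O$ contains the closure of $O_{s_0}$. Let $\xi$ be orthogonal to $\cA(O)\Omega$, and let $A_1,\dots,A_k\in\cA(O_{s_0})$. Then $\xi$ is orthogonal to
\[
U(x_1)A_1U(x_1)^*\cdots U(x_k)A_kU(x_k)^*\Omega
\]
for all small $x_1,\dots,x_k$. By positivity of the energy and the edge-of-the-wedge theorem, the same holds for all $x_1,\dots,x_k$. The previous step, with $s=s_0$, gives $\xi=0$.
\end{proof}

\section{The resonance obstruction in higher dimensions}\label{sec:higher}

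We prove Theorem~\ref{main higher}. The product of a right and a left field, translated along the edge of the wedges, converges weakly to a function of the total momentum. This function is an integral of the bicharacter that relates the two fields. A similar use of weak limits, with dilations in a chiral model, appears in Lechner--Scotti \cite{LSc22}.

Let $d\geq3$, and let $\rd p$ be the invariant measure on the mass shell of mass $m>0$ in $\R^d$. We work on the symmetric Fock space over $\mathrm L^2(\rd p)$, with total momentum $P$. Let
\[
\beta(p,q)=\kappa(p^0q^1-p^1q^0)+\beta_\perp(p,q),
\]
where $\kappa\neq0$ and $\beta_\perp$ is any real antisymmetric bilinear form in the remaining coordinates. The deformed creation operators are
\[
(a_\pm^\dagger(h)\Psi)(p_0,\dots,p_n)
=\frac1{\sqrt{n+1}}\sum_{j=0}^nh(p_j)\,e^{\pm\ri\beta(p_j,P)}\,
\Psi(p_0,\dots,\widehat{p_j},\dots,p_n).
\]
We denote their adjoints by $a_\pm(h)$. For a real test function $f$, put $f^+(p)=\int f(x)e^{\ri p\cdot x}\,\rd x$, and let $\phi_\pm(f)$ be the self-adjoint closure of $a_\pm^\dagger(f^+)+a_\pm(f^+)$.

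The Grosse--Lechner model attaches the fields $\phi_+$ to the translates of $W_R=\{x^1>|x^0|\}$ and the fields $\phi_-$ to the translates of $-W_R$. It is wedge-local for one sign of $\kappa$. We use only the Reeh--Schlieder property \cite{GL07}: for either field and any nonempty open region, the polynomials in the field generate a dense subspace from $\Omega$, and the vectors $f^+$ span a dense subspace of $\mathrm L^2(\rd p)$.

For $h,k\in\mathrm L^2(\rd p)$, define
\[
K_{h,k}(q)=\int\overline{h(p)}\,k(p)\,e^{-2\ri\beta(p,q)}\,\rd p.
\]

\begin{lemma}\label{edge}
Let $f_t$ and $g_t$ be the translates by $t$ of two real test functions $f$ and $g$ along the $x^2$-axis. For all vectors $\Psi,\Psi'$ of finite particle number,
\[
\lim_{t\to\infty}\langle\phi_+(f_t)\phi_-(g_t)\Psi,\Psi'\rangle
=\langle K_{f^+,g^+}(P)\Psi,\Psi'\rangle.
\]
\end{lemma}

\begin{proof}
Put $h=f_t^+$ and $k=g_t^+$. They differ from $f^+$ and $g^+$ by the same oscillating phase, so $K_{h,k}=K_{f^+,g^+}$. By the Riemann--Lebesgue lemma and dominated convergence, $\|a_-(k)\Psi\|$ and $\|a_+(h)\Psi'\|$ tend to zero. Thus only $a_+(h)a_-^\dagger(k)$ contributes to the limit. On an $n$-particle vector,
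\begin{align*}
(a_+(h)a_-^\dagger(k)\Psi)(p_1,\dots,p_n)
&=K_{h,k}(P)\Psi(p_1,\dots,p_n)\\
&\quad+\sum_{j=1}^nk(p_j)\int\overline{h(p)}\,e^{-\ri\beta(p,P)-\ri\beta(p_j,P+p)}\,
\Psi(p,\dots,\widehat{p_j},\dots)\,\rd p,
\end{align*}
where $P=p_1+\dots+p_n$. Each term of the sum tends to zero almost everywhere by the Riemann--Lebesgue lemma. It is dominated by the square integrable function $|g^+(p_j)|\int|f^+|\,|\Psi|\,\rd p$, so it tends to zero in norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main higher}]
Let $X$ commute with $\phi_+(f)$ for all real $f$ supported in a translate of $W_R$, and with $\phi_-(g)$ for all real $g$ supported in a translate of $-W_R$. Both wedges are invariant under translations along the $x^2$-axis. With $A_t=\phi_+(f_t)\phi_-(g_t)$, we therefore have
\[
\langle XA_t\Omega,\Psi\rangle=\langle X\Omega,A_t^*\Psi\rangle
\]
for every $\Psi$ of finite particle number. The vectors $A_t\Omega$ and $A_t^*\Psi$ have bounded norm and bounded particle number. Lemma~\ref{edge} gives
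\[
K_{h,k}(P)X\Omega=K_{h,k}(0)X\Omega
\]
for $h=f^+$ and $k=g^+$. By sesquilinearity and density, this holds for all $h,k\in\mathrm L^2(\rd p)$.

The products $\overline hk$ exhaust the separable space $\mathrm L^1(\rd p)$. Hence the spectral measure of $P$ in $X\Omega$ is carried by the resonance set
\[
\{q\in\R^d\mid e^{2\ri\beta(p,q)}=1\text{ for every }p\text{ on the mass shell}\}.
\]
For $q$ in this set, $\beta(p,q)$ is constant along the curve $p=m(\cosh\theta,\sinh\theta,0,\dots,0)$. Since $\kappa\neq0$, this forces $q^0=q^1=0$. The vacuum is the only state of zero energy, so $X\Omega=\lambda\Omega$ for some $\lambda\in\C$. The operator $X-\lambda$ then vanishes on the dense subspace generated from $\Omega$ by the fields of the left wedge. Hence $X=\lambda1$.
\end{proof}

\begin{thebibliography}{BDL90}
\bibitem[AL17]{AL17} S.~Alazzawi, G.~Lechner, \emph{Inverse scattering and local observable algebras in integrable quantum field theories}, Comm. Math. Phys. 354 (2017).
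\bibitem[BDL90]{BDL90} D.~Buchholz, C.~D'Antoni, R.~Longo, \emph{Nuclear maps and modular structures. I}, J. Funct. Anal. 88 (1990).
\bibitem[BL04]{BL04} D.~Buchholz, G.~Lechner, \emph{Modular nuclearity and localization}, Ann. Henri Poincar\'e 5 (2004).
\bibitem[BLS11]{BLS11} D.~Buchholz, G.~Lechner, S.~J.~Summers, \emph{Warped convolutions, Rieffel deformations and the construction of quantum field theories}, Comm. Math. Phys. 304 (2011).
\bibitem[GL07]{GL07} H.~Grosse, G.~Lechner, \emph{Wedge-local quantum fields and noncommutative Minkowski space}, J. High Energy Phys. 11 (2007), 012.
\bibitem[HM26]{HM26} C.~Houdayer, A.~Marrakchi, \emph{The classification of flows on $\mathrm{II}_1$ factors and Connes' bicentralizer problem}, arXiv:2609.11462.
\bibitem[Le03]{Le03} G.~Lechner, \emph{Polarization-free quantum fields and interaction}, Lett. Math. Phys. 64 (2003).
\bibitem[Le05]{Le05} G.~Lechner, \emph{On the existence of local observables in theories with a factorizing S-matrix}, J. Phys. A 38 (2005).
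\bibitem[Le08]{Le08} G.~Lechner, \emph{Construction of quantum field theories with factorizing S-matrices}, Comm. Math. Phys. 277 (2008).
\bibitem[LS14]{LS14} G.~Lechner, C.~Sch\"utzenhofer, \emph{Towards an operator-algebraic construction of integrable global gauge theories}, Ann. Henri Poincar\'e 15 (2014).
\bibitem[LSc22]{LSc22} G.~Lechner, C.~Scotti, \emph{Deformations of half-sided modular inclusions and non-local chiral field theories}, Comm. Math. Phys. 391 (2022).
\bibitem[Lo79]{Lo79} R.~Longo, \emph{Notes on algebraic invariants for non-commutative dynamical systems}, Comm. Math. Phys. 69 (1979).
\bibitem[Sc97]{Sc97} B.~Schroer, \emph{Modular localization and the bootstrap-formfactor program}, Nuclear Phys. B 499 (1997).
\bibitem[Si76]{Si76} B.~Simon, \emph{Universal diamagnetism of spinless Bose systems}, Phys. Rev. Lett. 36 (1976).
\bibitem[SZ17]{SZ17} F.~A.~Smirnov, A.~B.~Zamolodchikov, \emph{On space of integrable quantum field theories}, Nuclear Phys. B 915 (2017).
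\bibitem[Ta14]{Ta14} Y.~Tanimoto, \emph{Construction of two-dimensional quantum field models through Longo--Witten endomorphisms}, Forum Math. Sigma 2 (2014).
\bibitem[ZZ79]{ZZ79} A.~B.~Zamolodchikov, Al.~B.~Zamolodchikov, \emph{Factorized S-matrices in two dimensions as the exact solutions of certain relativistic quantum field theory models}, Ann. Physics 120 (1979).
\end{thebibliography}

\end{document}
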